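\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bp}{{\bf p}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vfi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Physical measures for wild spiral attractors}
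\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study four-dimensional flows with a double homoclinic connection to a saddle-focus, of the kind introduced by Turaev and Shilnikov, when the returning orbits wind many times around the cross-section. We prove that \emph{every} nearby vector field has a unique physical measure. Its basin has full volume in the trapping region and its support contains the saddle-focus. Moreover the flow is exponentially mixing, and the measure depends continuously on the vector field. No parameters are excluded, and no assumption is made on the sign of the central Lyapunov exponent.
\end{abstract}

\maketitle

\section{Introduction}

The long-term statistics of a chaotic flow $(Y_t)$ are described by its \emph{physical measures}. These are the invariant probabilities $\mu$ whose \emph{basin}, the set of points $p$ such that
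\[
\lim_{t\to\infty}\frac1t\int_0^t\vfi(Y_up)\,du=\int\vfi\,d\mu
\quad\text{for every continuous }\vfi,
\]
has positive volume. An equilibrium inside an attractor rules out uniform hyperbolicity, and the theory then depends on its eigenvalues.

For Lorenz-like attractors, where the leading eigenvalues are real, a great deal is known. Physical measures exist for all singular-hyperbolic and sectional-hyperbolic attractors \cite{APPV,LY}, and the classical Lorenz attractor mixes exponentially \cite{AM1}.

Much less is known when the equilibrium is a \emph{saddle-focus}, the source of the spiral chaos discovered by Shilnikov \cite{Sh}. A curve that crosses the stable manifold comes back as an infinite spiral, so the return map has infinitely many folds. Pacifico, Rovella and Viana \cite{PRV} modelled the unfolding of a double saddle-focus connection by circle maps with infinitely many critical points. They found chaotic behavior for a set of parameters of positive measure. For these parameters Ara\'ujo and Pacifico \cite{AP} constructed physical measures and studied their mixing and their stability. Both works concern the one-dimensional model. For the flows themselves one finds sinks \cite{OS} and small H\'enon-like attractors that avoid the equilibrium, see \cite{PR,Ho} and recently \cite{Ca}. In dimension three, robustly transitive attractors never contain a saddle-focus \cite{MPP}.

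Turaev and Shilnikov \cite{TS} showed that dimension four is different. There a double saddle-focus connection can give rise to a \emph{wild spiral attractor}. This is a chain transitive attractor which contains the saddle-focus, has no stable periodic orbits even after perturbation, and carries persistent homoclinic tangencies. See \cite{BKR} for a related construction in higher dimension and \cite{GKT} for numerical evidence in a polynomial system. To our knowledge, no physical measure has been constructed for these attractors. They are not sectional-hyperbolic, and the criteria of \cite{ABV,BV} need a dominated splitting with central exponents of known sign. The measures given by the general theorem of \cite{BB} need not be physical.

Our aim is to answer, for such flows, the questions that \cite{AP} treats for the one-dimensional model: existence and uniqueness of a physical measure, speed of mixing, and statistical stability. \emph{The answers hold for an open set of vector fields}, hence for all small parameters in every unfolding of the double connection.

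The result has two limitations. It is four-dimensional, and says nothing about the three-dimensional flows behind \cite{PRV,AP}. It also needs a certain winding parameter $B$ to be large, so it does not cover the particular example with $B=3$ in \cite{TS}.

The method comes from Tsujii's work on transversality. The idea of gaining Sobolev regularity because different preimages expand different covectors is developed in \cite{T1,AGT}, is applied to semiflows in \cite{T2}, and is formalized as \emph{virtual expansion} in \cite{T3}. We find this mechanism near a saddle-focus connection, where there is no invariant cone field and both the derivative and the return time are unbounded. We make the estimates uniform in $B$, and we use this uniformity to obtain uniqueness and to locate the support. The passage from resolvent bounds to decay of correlations follows \cite{Po,AGY}.

The results are stated in the rest of this section and the proof is outlined in Section~\ref{s.idea}. Section~\ref{s.reduction} reduces the flow to a surface map. Sections~\ref{s.aux} and~\ref{s.main} contain the estimates for its transfer operators. In Section~\ref{s.unique} we determine their peripheral spectrum, and in Section~\ref{s.support} we study the support of the invariant density. We return to the flow in Section~\ref{s.flow}. Section~\ref{s.const} deals with the dependence on the vector field.

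\subsection{Statement of the results}

Fix $0<\rho<1/2$, $\Omega\ne0$ and $\gamma\ge6$. On the box
$U=\{(x,w,z)\in\bR\times\bC\times\bR:|x|,|w|,|z|\le1\}$ consider the linear field
\[
\dot x=x,\qquad \dot w=(-\rho+i\Omega)w,\qquad \dot z=-\gamma z .
\]
The origin $O$ is a saddle-focus. On the face $|w|=1$ we write $w=e^{i\theta}$. The orbit entering at $(x,\theta,z)$, $x\neq0$, leaves after time $-\log|x|$ through one of the faces $x=\pm1$, with
\[
w=W(x,\theta)=|x|^\rho e^{i(\theta-\Omega\log|x|)} .
\]

The global geometry is given by two $C^\infty$ embeddings $G_\pm=(Q_\pm,R_\pm)$ of the closed unit disc into $\bR^2$, with $Q_\pm(0)=0$ and $\max|Q_\pm|<1$. Fix $\max|Q_\pm|<a<b<1$, and $c_*>0$ with $c_*|R_\pm|\le1/8$. Given $B\ge1$ and a small $\ep\ne0$, we attach to $U$ two flow tubes which carry the faces $x=\pm1$ to the face $|w|=1$ in time $1$, by
\begin{equation}\label{e.tube}
(w,z)\longmapsto(x,\theta,z)=\Big(Q_\pm(w),\ B\,R_\pm(w)\bmod2\pi,\ \pm\tfrac12+c_*R_\pm(w)+\ep z\Big).
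\end{equation}
For $|\ep|<\min\{\pi c_*/B,1/8\}$ these are embeddings with disjoint images. Let $X$ be a $C^\infty$ vector field on a $4$-manifold containing this configuration, and let $N$ be the union of $U$ and the two tubes. Then $X_t(N)\subset\operatorname{int}N$ for $t\ge2$. Since $Q_\pm(0)=0$, both unstable separatrices of $O$ are homoclinic. We call $B$ the \emph{winding parameter}.

We make one non-degeneracy assumption, where $\partial_\theta$ is the angular derivative in the disc.
\begin{itemize}
\item[(N)] For each sign and all $t,\beta\in\bR$, the following subsets of the curve $\{w\neq0:Q_\pm(w)=t\}$ have zero length:
\[
\{\partial_\theta(Q_\pm+\beta R_\pm)=0\}
\qquad\text{and}\qquad
\{d(R_\pm+\beta\log|w|)=0\}.
\]
\end{itemize}
It holds for the maps $G_\pm(w)=(A\re w,\im w)$, $0<A<1$, used in \cite{TS}: each set has at most one point. It also holds for a residual set of $G_\pm$. Indeed, a set of positive length forces vanishing to infinite order along the curve at some point, and this is excluded by Thom's transversality theorem.

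\subsection{Existence of physical measures}

\begin{maintheorem}\label{t.A}
Assume \emph{(N)}. There is $B_0=B_0(\rho,\Omega,G_\pm)$ such that, for every $B\ge B_0$ and every sufficiently small $\ep\neq0$, the field $X$ has a $C^7$ neighborhood $\cU$, in the space of $C^\infty$ vector fields, with the following property. Every $Y\in\cU$ has a physical measure $\mu_Y$ whose basin contains Lebesgue almost every point of $N$. The support of $\mu_Y$ contains the saddle-focus and both of its unstable separatrices.
\end{maintheorem}

In particular $\mu_Y$ is the only physical measure in $N$.

\subsection{Exponential decay of correlations}

\begin{maintheorem}\label{t.B}
For every $Y\in\cU$ and $0<\alpha\le1$ there are $C,c>0$ such that, for all $\alpha$-H\"older functions $\vfi,\psi$ and all $t\ge0$,
\[
\Big|\int(\vfi\circ Y_t)\,\psi\,d\mu_Y-\int\vfi\,d\mu_Y\int\psi\,d\mu_Y\Big|
\le Ce^{-ct}\|\vfi\|_{C^\alpha}\|\psi\|_{C^\alpha}.
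\]
\end{maintheorem}

\subsection{Continuous variation of the measures}

The measure $\mu_Y$ is built from an invariant density $h_Y$ of a surface map, obtained by collapsing strong stable leaves.

\begin{maincorollary}\label{c.C}
The map $Y\mapsto h_Y$ is continuous from $\cU$ to $L^2$, and $Y\mapsto\mu_Y$ is continuous in the weak$^*$ topology.
\end{maincorollary}

\section{Idea of the proof}\label{s.idea}

After collapsing the $z$ direction, the return map of $X$ becomes a map of the annulus,
\[
T(x,\theta)=\big(q_0(x,\theta),\,B\,r_0(x,\theta)\big),\qquad (q_0,r_0)=G_\pm\circ W,
\]
with return time $\tau_0=1-\log|x|$. For linear $G_\pm$, the restrictions of $q_0$ and $r_0$ to a segment $\theta=\text{const}$ are infinite-modal functions like those of \cite{PRV,AP}. The map $T$ expands area. It also turns expanded directions into non-expanded ones along whole curves, and the recurrence to these curves cannot be controlled for all perturbations.

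We therefore follow densities instead of orbits. A typical point has about $B$ preimages, spread along a level curve of $q_0$. Pull back a covector to all of them. It may fail to grow at some preimages, but by (N) these form a small proportion, whatever the covector is. So the transfer operator damps high frequencies. The same is true if the covector has a component in the time direction, and this gives exponential mixing.

The neighborhood of $x=0$, which contains all but finitely many turns of the spirals, is handled by interpolation. Its contribution is exponentially small in $L^2$, because $\rho<1/2$, and at most exponentially large in $H^2$. Hence it is small in $H^s$ for small $s$.

As $B\to\infty$ the angle becomes random, and $T$ is replaced by a Markov chain in $x$. The homoclinic connections allow this chain to jump close to $x=0$ from anywhere, which yields uniqueness. Finally, a truncated operator has a continuous eigenfunction carried by the support of the invariant density. So this support contains a disc, and then it must reach the stable manifold of the saddle-focus.

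\section{Reduction to a surface map}\label{s.reduction}

We regard $D=\{(x,\theta):|x|<b\}$ as a subset of the torus $\bT=(\bR/4\bZ)\times(\bR/2\pi\bZ)$. The functions $q_0,r_0,\tau_0$ are defined for $0<|x|\le1$. Put $\kappa=(1-2\rho)/2$.

Let $D_\pm$ be disjoint open subsets of $D$ whose union has full measure in $D$. A $C^3$ map $(q,r,\tau):D_+\cup D_-\to\bR^3$ is \emph{$\de$-admissible} if the following hold.
\begin{itemize}
\item[(A1)] $\Psi=(q,r)$ is injective on each of $D_\pm$, and $|q|<a$, $|r|\le C_*$, $\tau\ge1/2$. Moreover $\tau(y)\to\infty$ as $y$ tends to a point of $D\setminus(D_+\cup D_-)$.
\item[(A2)] $J=|\det D\Psi|\ge C_*^{-1}e^{\kappa\tau}$, and the derivatives of $q,r,\tau$ of orders $1,2,3$ are bounded by $C_*e^{4\tau}$.
\item[(A3)] The set $\{\de\le\pm x<b\}$ lies in $D_\pm$, and on it $(q,r,\tau)$ is $\de$-close to $(q_0,r_0,\tau_0)$ in $C^3$. For $|x|<\de$ we have $\tau\ge\frac12\log(1/\de)$.
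\end{itemize}
Here $C_*$ is a large constant, fixed in terms of $\rho,\Omega,G_\pm$. We write $C_0$ for constants that depend only on these data and on fixed cutoff functions. By (A1) and (A2),
\begin{equation}\label{e.tail}
\Leb\{\tau>t\}\le C_0e^{-\kappa t}.
\end{equation}
To an admissible triple and $B\ge1$ we associate the map $T=(q,\,Br\bmod2\pi)$.

\begin{proposition}\label{p.reduction}
Fix $B$, a sufficiently small $\ep$, and $\de>0$. Every $Y$ sufficiently $C^7$-close to $X$ has an invariant $C^4$ foliation by curves on a neighborhood of $N$, contracted exponentially with uniform constants. There is a cross-section $\Sigma_Y\simeq D\times[-1,1]$, made of leaves $\{y\}\times[-1,1]$, and a $\de$-admissible triple, such that $Y_{\tau(y)}$ maps the leaf of $y$ into the leaf of $T(y)$. The foliation depends continuously on $Y$ in $C^4$.
\end{proposition}

\begin{proof}
The $z$-lines in $U$ and their images in the tubes form a smooth $X$-invariant foliation, because \eqref{e.tube} sends $z$-lines to $z$-lines. Extend it by the flow to a small compact neighborhood $N'$ of $N$, and let $E$ be its tangent line field. Consider the cocycle bound
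\[
\|DX_t|E\|\cdot\|(DX_t)^{-1}\text{ on }TN'/E\|\cdot\|DX_t\|^5 .
\]
Time $t$ spent in $U$ contributes at most $e^{(-\gamma+\rho+5)t}\le e^{-t/2}$. Crossing a tube contributes at most $C|\ep|$, where $C$ depends on $B$ but not on $\ep$. So for small $\ep$ there is $t_0$ such that this quantity and $\|DX_{t_0}|E\|$ are less than $1$ on $N'$, and $X_{t_0}(N')\subset\operatorname{int}N$. These conditions are open.

We apply the $C^r$ section theorem \cite[Theorem 3.5]{HPS}, as in \cite{AM2}. It concerns a $C^r$ fibre contraction over an overflowing diffeomorphism. If the contraction rate, times the $r$-th power of the norm of the derivative of the inverse base map, is less than $1$, then the unique invariant section is $C^r$, with locally uniform bounds. We use it with $r=5$, for the action of $DY_{-t_0}$ on lines near $E$. This gives a line field $E_Y$, uniformly bounded in $C^5$. It is continuous in $Y$ in the $C^0$ topology, hence in $C^4$. By uniqueness it is invariant under the flow. Its integral curves are the leaves.

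Let $\Sigma_Y$ be the union of the leaves through $D\subset\{|w|=1,\ z=0\}$. Near $U$, the projection along leaves onto $\{z=0\}$ sends $Y$ to a three-dimensional field $\bar Y$, which is $C^3$-close to $\dot x=x$, $\dot w=(-\rho+i\Omega)w$. A $\bar Y$-orbit starting in $D$ either lies in the stable manifold of the equilibrium, or reaches one of the faces $x=\pm1$ transversally. This defines $D_\pm$ and passage maps that are injective on $D_\pm$. The passage time tends to infinity at the stable manifold.

The divergence of $\bar Y$ exceeds $\kappa$. So Liouville's formula bounds the Jacobian of a passage of duration $t$ from below by $C_0^{-1}e^{\kappa t}$. The eigenvalues of the symmetric part of $D\bar Y$ are less than $1.1$. So Gronwall's inequality bounds the derivatives of order at most $3$ of the passage map and of its duration by $C_0e^{4t}$.

The remaining trip through a tube takes time close to $1$. On the space of leaves it induces a map $(Q,BR)$, with $(Q,R)$ arbitrarily $C^3$-close to $G_\pm$. Composing the two passages gives (A1) and (A2). Property (A3) follows from continuous dependence over bounded times.
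\end{proof}

Sections~\ref{s.aux} to~\ref{s.support} deal with an arbitrary $\de$-admissible triple, for large $B$ and small $\de$.

\section{Auxiliary lemmas}\label{s.aux}

\subsection{Transfer operators}
Take a smooth $\beta:\bR\to[0,1]$, supported in $(-1,1)$, with $\sum_{j\in\bZ}\beta(\cdot-j)=1$. Take a smooth $\chi(x)\in[0,1]$, supported in $|x|<b$ and equal to $1$ for $|x|\le a$. Set
\[
\beta_j=\chi\cdot\beta(\tau-j),\qquad \chi_k=\sum_{j=0}^k\beta_j,\qquad\chi_\infty=\chi .
\]
By (A1), each $\beta_j$ has compact support in $D_+\cup D_-$.

We factor the transfer operator of $T$ through the cylinder $(\bR/4\bZ)\times\bR$, putting
\[
Vf=\sum_\pm (f/J)\circ(\Psi|_{D_\pm})^{-1},\qquad
\cA g(x,\theta)=\frac1B\sum_{j\in\bZ}g\Big(x,\frac{\theta+2\pi j}{B}\Big).
\]
For $\zeta=\sigma+i\omega\in\bC$ and $k\le\infty$ define
\[
\cL^k_\zeta f=\cA V(e^{-\zeta\tau}\chi_kf),\qquad \cL_\zeta=\cL_\zeta^\infty .
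\]
These functions are supported in $|x|\le a$. On functions with such support, $\cL_0$ is the usual transfer operator of $T$. Note that $V$ does not depend on $B$.

\subsection{Norms}
Fix $\omega\in\bR$ and $\lambda\ge1$. For a Euclidean norm $n$ on $\bR^3$ and $0\le s\le2$ let
\[
\|f\|_{s,n}^2=\sum_{\xi,l}\big(\lambda^2+n(\xi,l,\omega)^2\big)^s|\hat f(\xi,l)|^2,
\]
where $(\xi,l)$ runs over the frequencies of $\bT$. We normalize so that $s=0$ gives the $L^2$ norm, written $\|f\|_0$. The same formula, with an integral in the second frequency, is used on the cylinder. We recall three elementary facts.

First, these are weighted $\ell^2$ norms, so they interpolate exactly. An operator with norm $M_0$ for $s=0$ and $M_2$ for $s=2$ has norm at most $M_0^{1-s/2}M_2^{s/2}$ in between.

Second, for $s=2$ and $F(y,t)=f(y)e^{i\omega t}$ we have
\[
\|f\|^2_{2,n}=\lambda^4\|F\|_0^2+2\lambda^2\|\nabla F\|_0^2+\|\nabla^2F\|_0^2 ,
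\]
where derivatives are taken in $(y,t)$ and measured with $n$, and integrals are taken in $y$. The map $f\mapsto V(e^{-i\omega\tau}f)$ corresponds to pushing forward the density $F$ by
\[
\hat\Psi(y,t)=(\Psi(y),\,t+\tau(y)).
\]
Hence the bounds given by the chain rule do not depend on $\omega$.

Third, put $n^B(\xi,l,\omega)=n(\xi,Bl,\omega)$. If $g$ is supported in a horizontal strip of height $\ell\ge2\pi/B$, then
\begin{equation}\label{e.A}
\|\cA g\|^2_{s,n^B}\le\ell\,\|g\|_{s,n}^2\qquad\text{for }s=0\text{ and }s=2.
\end{equation}
Indeed the sum defining $\cA g$ has at most $\ell B$ non-zero terms, and Cauchy--Schwarz gives the case $s=0$. The case $s=2$ follows, because $\cA$ intertwines the corresponding differential operators with constant coefficients.

Given $P,K\ge1$, we use the norms
\[
m(\xi,l,\omega)^2=\xi^2+K^2l^2+P^{-2}\omega^2,\qquad
m_*(\xi,\eta,\omega)^2=\xi^2+P^{-2}(\eta^2+\omega^2),
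\]
and we abbreviate $\|f\|_s=\|f\|_{s,m}$. This is a norm on the Sobolev space $H^s(\bT)$. We always assume $B\ge PK$, so that
\begin{equation}\label{e.m}
m\le m_*^B .
\end{equation}
In an estimate for $\cL_\zeta$ the norm is always taken with $\omega=\im\zeta$.

\subsection{Passages near the saddle-focus}

\begin{lemma}\label{l.rough}
There is $s_0>0$, depending only on $\rho$, with the following property. Let $A$ be a $C^2$ function on $D_+\cup D_-$ with $|A|\le e^{\kappa\tau/8}$, whose first and second derivatives are bounded by $e^{10\tau}$. Then for $0\le s\le s_0$, $j\ge0$ and $\omega\in\bR$,
\[
\|\cA V(e^{-i\omega\tau}A\beta_jf)\|_s\le C_0P^se^{-\kappa j/4}\|f\|_s .
\]
\end{lemma}

\begin{proof}
On the support of $\beta_j$ we have $|\tau-j|\le1$. By (A1), (A2) and \eqref{e.A}, the operator has norm at most $C_0e^{\kappa j/8-\kappa j/2}$ in $L^2$.

By (A2), on the same set the derivatives of order at most $2$ of $A\beta_j/J$ and of the inverse branches of $\hat\Psi$ are bounded by $C_0e^{Mj}$, for an absolute constant $M$. Let $|\cdot|$ be the standard norm of $\bR^3$. We have $m_*\le|\cdot|\le Pm$. So the chain rule, \eqref{e.A} and \eqref{e.m} bound the operator by $C_0P^2e^{M'j}$ for $s=2$, with $M'$ absolute. Now interpolate, and take $s_0$ small.
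\end{proof}

\subsection{Most preimages expand a given covector}
For $\bp=(\xi,\eta,\omega)$ and $y=(x,\theta)$ write
\[
\Gamma_y(\bp)=\xi\,dq_0(y)+\eta\,dr_0(y)+\omega\,d\tau_0(y)=\Gamma^x\,dx+\Gamma^\theta\,d\theta,
\qquad n_y(\bp)=m(\Gamma^x,\Gamma^\theta,\omega).
\]
Thus $n_y(\bp)$ is the size of the pull-back of $\bp$ by the unperturbed map $\hat\Psi$. Let $D^k=\{e^{-k-2}\le|x|\le1\}$ and
\[
\Theta_s=\sup_{t\in\bR,\ \bp\ne0}\ \int_{\{q_0=t\}\cap D^k}\Big(\frac{m_*(\bp)}{n_y(\bp)}\Big)^{2s}|dr_0| .
\]
Let $\Theta_s'$ be the same supremum restricted to $\omega=0$. The total $|dr_0|$-measure of a level set is at most $C_0$.

\begin{lemma}\label{l.trans}
For every $k$ there is $C(k)\ge1$ with the following property. Given $\vartheta>0$, for every sufficiently large $P$ there is $K$ such that, for $0\le s\le2$,
\[
\Theta_s\le C_0P^{-s}+\vartheta\,(C(k)P)^{2s},\qquad
\Theta'_s\le C_0P^{-s}+\vartheta\,C(k)^{2s}.
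\]
\end{lemma}

\begin{proof}
We may assume $|\bp|=1$, so that $m_*(\bp)\le1$. The linear map $\bp\mapsto(\Gamma_y(\bp),\omega)$ is invertible, uniformly for $y\in D^k$. So $m_*/n_y\le C(k)P$ in general, and $m_*/n_y\le C(k)$ when $\omega=0$. It remains to arrange that the set
\[
Z=\{y\in D^k:\ q_0(y)=t,\ m_*(\bp)>P^{-1/2}n_y(\bp)\}
\]
has measure at most $\vartheta$, for all $t$ and $\bp$.

Suppose first that $|\xi|\le1/P$. Then $m_*(\bp)\le2/P$, so $|\Gamma_y(\bp)|\le2P^{-1/2}$ on $Z$, whatever $K$ is. Assume that the measure of $Z$ exceeds $\vartheta$ along a sequence $P\to\infty$. Pass to limits of $t$ and $\bp$, and parametrize the level sets by $r_0$. By compactness of $D^k$ and Fatou's lemma, $\eta\,dr_0+\omega\,d\tau_0$ vanishes on a subset of positive measure of a level set, for some $(\eta,\omega)\neq0$. In the coordinate $w=W(y)$ we have $r_0=R_\pm$ and $\tau_0=1-\rho^{-1}\log|w|$. So this contradicts the second part of (N) if $\eta\ne0$, and it is impossible if $\eta=0$. This settles the first case for all large $P$.

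Now fix such a $P$, and suppose $|\xi|\ge1/P$. On $Z$ we have $|\Gamma^\theta|\le P^{1/2}/K$. Since $\tau_0$ does not depend on $\theta$,
\[
\Gamma^\theta=\partial_\theta(\xi Q_\pm+\eta R_\pm)\circ W .
\]
The same compactness argument, with the first part of (N), shows that the measure of $Z$ tends to $0$ as $K\to\infty$, uniformly in $t$ and $\bp$.
\end{proof}

\section{The main estimate}\label{s.main}

In the next statement it is essential that $C_0$ depends on none of $k,P,K,B,\omega$.

\begin{proposition}\label{p.main}
Given $k<\infty$, $P$ and $K$, there are $\lambda$ and $\sigma_1>0$ such that, for all large $B$, small $\de$, $|\re\zeta|\le\sigma_1$ and $0\le s\le2$,
\[
\|\cL_\zeta^kf\|_s^2\le C_0\Theta_s\|f\|_s^2+C_0\lambda^{2s}\|f\|_0^2 .
\]
If $\im\zeta=0$, then $\Theta_s$ may be replaced by $\Theta_s'$.
\end{proposition}

\begin{proof}
\emph{Step 1: the patches.} For small $\de$, (A3) shows that $\supp\chi_k$ lies in $\{e^{-k-1}\le|x|\le b\}$, a compact subset of the interior of $D^k$. For $\ell>0$ and $\nu=(\pm,i,j)$ put
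\[
\phi_\nu=\beta(q_0/\ell-i)\,\beta(r_0/\ell-j)\quad\text{on }\{\pm x>0\}.
\]
We keep only the finitely many $\nu$ for which $\supp\phi_\nu$ meets that compact set.

Let $S_\nu$ be the open square of side $4\ell$ centered at $(i\ell,j\ell)$. For small $\ell$ it is the diffeomorphic image under $(q_0,r_0)$ of a set $U_\nu\subset D^k\cap\{\pm x>0\}$. Let $y_\nu\in U_\nu$ correspond to the center, and write $n_\nu=n_{y_\nu}$. We fix $\ell$ so small that
\begin{equation}\label{e.freeze}
n_\nu/2\le n_y\le2n_\nu\qquad\text{for }y\in U_\nu .
\end{equation}
Choose smooth $\tilde\phi_\nu$ with values in $[0,1]$, supported in $U_\nu$ and equal to $1$ on $\supp\phi_\nu$. The sets $U_\nu$ overlap at most $16$ times.

Take $\de$ so small that $\Psi(\supp\chi_k\phi_\nu)\subset S_\nu$, and that on these supports \eqref{e.freeze} holds, with $3$ in place of $2$, for the norms computed from $(q,r,\tau)$. Take $B\ge2\pi/\ell$ and $e^{\sigma_1(k+1)}\le2$. Put
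\[
f_\nu=\cL_\zeta^k(\phi_\nu f),\qquad F_i=\sum_{\nu=(\pm,i,\cdot)}f_\nu .
\]
Then $\cL^k_\zeta f=\sum_iF_i$, and $F_i$ is supported in $|x-i\ell|\le2\ell$.

\emph{Step 2: three bounds.} If $\lambda$ is large enough, independently of $B$ and $\omega$, then
\begin{align}
\sum_\nu\|\tilde\phi_\nu f\|_s^2&\le C_0\|f\|_s^2,\label{e.a}\\
\|f_\nu\|^2_{s,n_\nu^B}&\le C_0\,\ell\,\|\tilde\phi_\nu f\|_s^2,\label{e.b}\\
\Big\|\sum_iF_i\Big\|_s^2&\le C_0\sum_i\|F_i\|_s^2 .\label{e.c}
\end{align}
These are bounds for three linear operators:
\[
f\mapsto(\tilde\phi_\nu f)_\nu,\qquad g\mapsto\cL_\zeta^k(\phi_\nu g),\qquad (F_i)_i\mapsto\sum_i\tilde\chi_iF_i .
\]
Here $\tilde\chi_i(x)$ are cutoffs equal to $1$ on $|x-i\ell|\le2\ell$ and supported in $|x-i\ell|\le3\ell$. By interpolation it suffices to treat $s=0$ and $s=2$.

For $s=0$, the first and third bounds follow from bounded overlap. The second follows from $J\ge C_*^{-1}$ and \eqref{e.A}.

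For $s=2$, use \eqref{e.A} to remove $\cA$ from the second operator, and expand by the Leibniz and chain rules. Consider the terms in which every derivative falls on the argument of the operator. They obey the same bounds as for $s=0$. For the second operator this uses \eqref{e.freeze}, which says that $D\hat\Psi^*$ carries the norm $n_\nu$ to the norm $m$ up to a factor $3$. In every other term the argument carries fewer derivatives, and the coefficient is bounded in terms of $k,P,K,\ell$ only. Such a term is smaller by a factor $O(1/\lambda)$, and is absorbed when $\lambda$ is large.

\emph{Step 3: summing over preimages.} Fix $i$ and a frequency $(\xi,l)$ such that $\bp=(\xi,Bl,\omega)\ne0$. By \eqref{e.m} and Cauchy--Schwarz, with sums over $\nu=(\pm,i,\cdot)$,
\[
m(\xi,l,\omega)^{2s}|\hat F_i(\xi,l)|^2\le
\sum_\nu\Big(\frac{m_*(\bp)}{n_\nu(\bp)}\Big)^{2s}\cdot
\sum_\nu n_\nu(\bp)^{2s}|\hat f_\nu(\xi,l)|^2 .
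\]
The segments $\{q_0=i\ell,\ |r_0-j\ell|<\ell/2\}\cap U_\nu$ are disjoint and have measure $\ell$. So, by \eqref{e.freeze}, the first sum is at most $16\Theta_s/\ell$, or $16\Theta_s'/\ell$ if $\omega=0$. Summing over the frequencies and over $i$, and using \eqref{e.b} and \eqref{e.a}, we get
\[
\sum_i\sum_{\xi,l}m(\xi,l,\omega)^{2s}|\hat F_i(\xi,l)|^2\le C_0\Theta_s\|f\|_s^2 .
\]
Each $F_i$ is a sum of at most $C_0/\ell$ terms. So \eqref{e.b} and \eqref{e.a} with $s=0$ also give $\sum_i\|F_i\|_0^2\le C_0\|f\|_0^2$. Since $(\lambda^2+m^2)^s\le2\lambda^{2s}+2m^{2s}$, the proposition follows from \eqref{e.c}.
\end{proof}

\begin{corollary}\label{c.LY}
There are $s\in(0,s_0]$, $P$, $K$, $\lambda$, $k_0$, $\omega_0$, $C_1$ and $\sigma_0\in(0,\kappa/16]$ such that the following hold for all large $B$ and small $\de$.
\begin{enumerate}
\item $\zeta\mapsto\cL_\zeta$ is a holomorphic family of operators on $H^s$ near $|\re\zeta|\le\sigma_0$.
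\item $\|\cL_\zeta f\|_s\le\frac34\|f\|_s$ whenever $|\re\zeta|\le\sigma_0$ and $|\im\zeta|\ge\omega_0$.
\item $\|\cL^k_{i\omega}f\|_s\le\frac34\|f\|_s+C_1\|f\|_{L^1}$ for $k_0\le k\le\infty$ and $|\omega|\le\omega_0$.
\end{enumerate}
Moreover, for each finite $k$ there are a norm $\|\cdot\|'$ on $H^2$ and a constant $C_2$ such that, for all large $B$ and small $\de$,
\begin{equation}\label{e.H2}
\|\cL_0^kf\|'\le\tfrac34\|f\|'+C_2\|f\|_{L^1}.
\end{equation}
\end{corollary}

\begin{proof}
Let $C_0$ be large enough for Lemmas~\ref{l.rough} and~\ref{l.trans} and Proposition~\ref{p.main}, including the case $A=e^{-\sigma\tau}$, $|\sigma|\le\kappa/8$, of Lemma~\ref{l.rough}. Choose successively $\Lambda>1$, $k_0$ and $\vartheta$ so that
\[
C_0^2/\Lambda\le\tfrac1{32},\qquad
C_0\Lambda\sum_{j>k_0}e^{-\kappa j/4}\le\tfrac14,\qquad
2C_0\vartheta\Lambda^2\le\tfrac1{32}.
\]
Apply Lemma~\ref{l.trans} with $k=k_0$. Take $P$ so large that the number $s$ defined by $P^s=\Lambda$ satisfies $s\le s_0$ and $C(k_0)^{2s}\le2$. Then $C_0\Theta_s\le1/16$.

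We apply Proposition~\ref{p.main} to $\cL_\zeta^{k_0}$, and Lemma~\ref{l.rough} to the terms $\beta_j$ with $j>k_0$. For some $\sigma_0>0$ and $C$, and all $k_0\le k\le\infty$, this gives
\[
\|\cL_\zeta^kf\|_s\le\tfrac12\|f\|_s+C\|f\|_0\qquad(|\re\zeta|\le\sigma_0).
\]
Each term $\beta_j$ contributes an entire function of $\zeta$ and the series converges locally uniformly, which proves (1). Item (2) follows from $\|f\|_0\le(P/|\omega|)^s\|f\|_s$. Splitting the Fourier series at a large frequency gives $C\|f\|_0\le\frac14\|f\|_s+C_1\|f\|_{L^1}$, which proves (3).

For \eqref{e.H2}, use Lemma~\ref{l.trans} with new values of $\vartheta,P,K$ to make $C_0\Theta_2'\le1/4$. Then apply Proposition~\ref{p.main} with $s=2$ and $\zeta=0$, and split the Fourier series again.
\end{proof}

From now on $s$ is fixed as in the corollary. The operators $\cL^k_{i\omega}$ do not increase the $L^1$ norm, so item (3) iterates to
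\[
\|(\cL^k_{i\omega})^nf\|_s\le(3/4)^n\|f\|_s+4C_1\|f\|_{L^1}.
\]
By Hennion's theorem \cite{He}, such an inequality, on a Banach space compactly embedded in $L^1$, bounds the essential spectral radius by $3/4$. This applies on $H^s$ and on its closed invariant subspaces. By \eqref{e.H2} it also applies to $\cL_0^k$ on $H^2$.

\section{Uniqueness of the invariant density}\label{s.unique}

\begin{proposition}\label{p.unique}
The following hold for all large $B$ and small $\de$.
\begin{enumerate}
\item The number $1$ is a simple eigenvalue of $\cL_0$ on $H^s$, and the rest of the spectrum lies in a disc of radius less than $1$. The eigenfunction is a probability density $h$ with $\|h\|_s\le4C_1$.
\item The operator $1-\cL_{i\omega}$ is invertible on $H^s$ for every real $\omega\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The powers of $\cL_0$ are bounded, so there are no Jordan blocks on the unit circle. A limit of Ces\`aro averages of the iterates of a smooth probability density supported in $|x|\le a$ is an invariant density $h$. Its bound follows from Corollary~\ref{c.LY}(3).

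Suppose that the proposition fails for sequences $B_n\to\infty$ and $\de_n\to0$. By quasi-compactness and Corollary~\ref{c.LY}(2), there are $f_n\in H^s$ with
\[
\cL_{i\omega_n}f_n=\alpha_nf_n,\qquad|\alpha_n|=1,\qquad|\omega_n|\le\omega_0,\qquad\|f_n\|_{L^1}=1,
\]
and such that, along a subsequence, one of the following holds:
\[
\text{(a)}\ \ \omega_n=0\ \text{ and }\int f_n=0;\qquad\qquad
\text{(b)}\ \ \omega_n\ne0\ \text{ and }\ \alpha_n=1 .
\]
We have $\|f_n\|_s\le4C_1$. So we may assume that $f_n\to f$ in $L^2$, $\omega_n\to\omega$ and $\alpha_n\to\alpha$. Note that $\|f\|_{L^1}=1$.

By (A3), the functions $g_n=V(e^{-i\omega_n\tau}f_n)$, computed with the $n$-th triple, converge in $L^1$ of the cylinder to the corresponding function for $(q_0,r_0,\tau_0)$. To see this, approximate $f$ by smooth functions vanishing near $x=0$, and use that $V$ does not increase $L^1$ norms. The Fourier coefficient of $\alpha_nf_n=\cA g_n$ at $(\xi,l)$ is a fixed multiple of $\hat g_n(\xi,B_nl)$. For $l\ne0$ it tends to $0$, by the Riemann--Lebesgue lemma. So $f$ depends only on $x$. From $l=0$ we obtain, for every bounded measurable $\psi$,
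\begin{equation}\label{e.chain}
\alpha\int\psi(x)f(x)\,dx=\frac1{2\pi}\iint\psi(q_0(x,\theta))\,e^{-i\omega\tau_0(x)}f(x)\,d\theta\,dx .
\end{equation}

Let $u=f/|f|$ where $f\ne0$, and $u=0$ elsewhere. Taking $\psi=\bar u$ in \eqref{e.chain}, we have equality in the triangle inequality. Hence
\begin{equation}\label{e.phase}
u(q_0(x,\theta))=\bar\alpha\,e^{-i\omega\tau_0(x)}u(x)
\quad\text{for almost every }(x,\theta)\text{ with }f(x)\ne0 .
\end{equation}
Smooth maps of the circle send null sets to null sets. So for almost every $x$ with $f(x)\neq0$, the function $u$ equals the right-hand side of \eqref{e.phase} almost everywhere on the interval
\[
I(x)=Q_\pm(\{|w|=|x|^\rho\}).
\]
The function $Q_\pm$ has no critical points, so its extrema on a closed disc are attained only on the boundary. Since $Q_\pm(0)=0$, \emph{every $I(x)$ is a neighborhood of $0$}.

It follows that the right-hand side of \eqref{e.phase} is a constant $u_0$ of modulus $1$, and that $u=u_0$ almost everywhere near $0$. So $e^{-i\omega\tau_0(x)}=\alpha$ for almost every small $x$, which forces $\omega=0$ and $\alpha=1$. Then $u=u_0$ wherever $f\ne0$. That is, $f=u_0|f|$.

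In case (a) this contradicts $\int f=0$. In case (b), integrating the eigenvalue equation gives
\[
\int\frac{e^{-i\omega_n\tau}-1}{\omega_n}\,f_n=0 .
\]
By (A3) and \eqref{e.tail}, the fraction converges to $-i\tau_0$ in $L^2(D)$. So $\int\tau_0f=0$, which again contradicts $f=u_0|f|$.
\end{proof}

In particular $\cL_0^nf\to h\int f$ in $L^1$, for every $f\in L^1$ supported in $|x|\le a$. Therefore $h\,dy$ is ergodic for $T$, and Lebesgue almost every orbit in $D$ eventually enters any given set of full $h\,dy$-measure.

\section{The support reaches the stable manifold}\label{s.support}

Let $S$ be the support of $h\,dy$. It is a closed subset of $\{|x|\le a\}$, and $T(S\cap D_\pm)\subset S$. Functions in $H^s$ need not be continuous, so the next result needs a separate argument.

\begin{proposition}\label{p.support}
For all large $B$ and small $\de$, the function $\tau$ is unbounded on both $S\cap D_+$ and $S\cap D_-$.
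\end{proposition}

\begin{proof}
In this proof, \emph{uniform} means independent of $B$ and of the triple. We first show that $S$ contains a disc of uniform radius.

By \eqref{e.tail} we can fix a uniform $k\ge k_0$ with $8C_1\Leb\{\tau>k\}^{1/2}\le1/10$. Let $f\ge0$ be supported in $|x|\le a$, with $\|f\|_s\le8C_1\int f$. By Cauchy--Schwarz and Corollary~\ref{c.LY}(3),
\[
\int\cL_0^kf\ge\frac9{10}\int f,\qquad
\|\cL_0^kf\|_s\le7C_1\int f\le8C_1\int\cL_0^kf .
\]
Starting from $f=h$, we get $\int(\cL_0^k)^nh\ge(9/10)^n$ for all $n$.

The functions in $H^s$ supported in $S$ form a closed $\cL_0^k$-invariant subspace containing $h$. On it the spectral radius is at least $9/10$, and the essential spectral radius is at most $3/4$. So it contains an eigenfunction $g$, with $\|g\|_{L^1}=1$, whose eigenvalue has modulus at least $9/10$.

Suppose that an operator is bounded on two Banach spaces, one continuously and densely embedded in the other. Then its eigenvalues of modulus larger than both essential spectral radii, and their eigenspaces, are the same in the two spaces \cite[Lemma A.1]{BT}. Hence $g\in H^2$, and \eqref{e.H2} gives $\|g\|'\le7C_2$. By Sobolev's embedding, $g$ has a uniformly bounded $C^{1/2}$ norm. Since $\|g\|_{L^1}=1$, it does not vanish on some disc of uniform radius. This disc lies in $S$.

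The disc contains a smaller one, of uniform radius and at a uniform distance from $x=0$. By (A3), for small $\de$ the $\Psi$-image of the smaller disc contains a square of uniform side $2d$, with sides parallel to the axes. For $B\ge\pi/d$, its $T$-image therefore contains an annulus $I\times(\bR/2\pi\bZ)$ with $|I|=2d$. So $S$ contains a circle $\{x=x_1\}$ with $|x_1|\ge d$.

As we saw in Section~\ref{s.unique}, $q_0$ takes both signs on this circle. In fact it takes values above $d'$ and below $-d'$, for a uniform $d'>0$. For small $\de$, the $T$-image of the circle is thus a curve in $S$ which meets both $D_+$ and $D_-$. By (A1), $\tau$ tends to infinity where this curve leaves $D_+$, and also where it leaves $D_-$.
\end{proof}

\section{Physical measure and mixing for the flow}\label{s.flow}

Fix $B_0$ and $\de$ so that the results of Sections~\ref{s.main} to~\ref{s.support} hold for all $B\ge B_0$. Given $B\ge B_0$ and a small $\ep$, let $\cU$ be a neighborhood as in Proposition~\ref{p.reduction}, and let $Y\in\cU$. From now on $C$ and $c$ may depend on $Y$.

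\subsection{Proof of Theorem~\ref{t.A}}
Let $T_t$ be the suspension semiflow of $T$ on
\[
\hat D=\{(y,u):0\le u<\tau(y)\}.
\]
It preserves the ergodic probability $d\hat\mu=\bar\tau^{-1}h\,dy\,du$, where $\bar\tau=\int\tau h$ is finite by \eqref{e.tail}. Put $\iota(y,u)=Y_u(y,0)$. The points $Y_t\iota(p)$ and $\iota T_t(p)$ lie on the same leaf, at a bounded distance along it. So, if $F$ is Lipschitz along leaves with constant $L$,
\begin{equation}\label{e.shadow}
\big|F\circ Y_{v+t}\circ\iota-F\circ Y_v\circ\iota\circ T_t\big|\le CLe^{-cv}\qquad(t,v\ge0).
\end{equation}
Integrating against $\hat\mu$, we see that $(Y_v\circ\iota)_*\hat\mu$ converges, as $v\to\infty$, to an invariant probability $\mu_Y$. For continuous $F$ as above,
\begin{equation}\label{e.mu}
\Big|\int F\,d\mu_Y-\int F\circ Y_v\circ\iota\,d\hat\mu\Big|\le CLe^{-cv}.
\end{equation}

Let $\vfi$ be Lipschitz and let $v$ be a positive integer. By Birkhoff's theorem and the end of Section~\ref{s.unique}, for Lebesgue almost every $y\in D$ the time averages of $\vfi\circ Y_v\circ\iota$ along $T_t(y,0)$ converge to its $\hat\mu$-integral. Let $v\to\infty$, using \eqref{e.shadow} and \eqref{e.mu}, and let $\vfi$ run over a countable dense set. This shows that $(y,0)$ is in the basin of $\mu_Y$, and then so is its whole leaf.

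Every orbit starting in $N$, except those in the stable manifold of the saddle-focus, meets $\Sigma_Y$. The map sending a point to the leaf where its orbit meets $\Sigma_Y$ is locally a $C^1$ submersion. So the basin has full volume in $N$.

Let $y\in S\cap D_\pm$, and let $\Delta$ be a small closed disc around $y$. Consider the compact set $\bigcup_{0\le u\le u_0}Y_u(\Delta\times[-1,1])$, with $u_0>0$ small. By invariance of $\hat\mu$, each measure $(Y_v\circ\iota)_*\hat\mu$ gives it mass at least $\hat\mu(\Delta\times[0,u_0])>0$. So $\mu_Y$ gives it positive mass too. Hence $\supp\mu_Y$ meets the leaf of $y$.

By Proposition~\ref{p.support}, $\supp\mu_Y$ therefore contains orbits that spend arbitrarily long times in the box before leaving it, through either face. These orbits accumulate on the saddle-focus and on both separatrices. Theorem~\ref{t.A} is proved.

\subsection{Proof of Theorem~\ref{t.B}}
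A H\"older function is uniformly approximated by $C^2$ functions, with polynomial relations between the error and the $C^2$ norm. So it suffices to treat $\vfi,\psi$ with $C^2$ norm at most $1$. Let
\[
\cC(t)=\int(\vfi\circ Y_t)\,\psi\,d\mu_Y .
\]
This is a Lipschitz function of $t$. For $v\ge0$ put
\[
\vfi_v=\vfi\circ Y_v\circ\iota,\qquad\psi_v=\psi\circ Y_v\circ\iota,\qquad
\cC_v(t)=\int(\vfi_v\circ T_t)\,\psi_v\,d\hat\mu .
\]
The function $(\vfi\circ Y_t)\psi$ is Lipschitz along leaves, uniformly in $t\ge0$. So \eqref{e.mu} and \eqref{e.shadow} give
\begin{equation}\label{e.Cv}
|\cC(t)-\cC_v(t)|\le Ce^{-cv}\qquad(t\ge0).
\end{equation}

The points $(y,u)$ with $u+t<\tau(y)$ contribute at most
\[
C\int_{\{\tau>t\}}\tau h\le Ce^{-\kappa t/4}
\]
to $\cC_v(t)$, by \eqref{e.tail}. Let $\cC_v^+(t)$ be the contribution of the other points, and split it according to the number $n\ge1$ of returns before time $t$. For $\re\zeta>0$, Fubini's theorem gives
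\begin{equation}\label{e.Laplace}
\int_0^\infty e^{-\zeta t}\cC_v^+(t)\,dt=\sum_{n\ge1}\int_D g_\zeta\cdot\cL_\zeta^n(A_\zeta h)\,dy,
\end{equation}
where
\[
g_\zeta(y)=\int_0^{\tau(y)}e^{-\zeta u}\vfi_v(y,u)\,du,\qquad
A_\zeta(y)=\frac1{\bar\tau}\int_0^{\tau(y)}e^{\zeta u}\psi_v(y,u)\,du .
\]

Let $\zeta=\sigma+i\omega$ with $|\sigma|\le\sigma_0$. By \eqref{e.tail}, $g_\zeta$ is holomorphic in $\zeta$ and bounded in $L^2$. The Gronwall estimate of Proposition~\ref{p.reduction} applies to $Y$ in the box as well, so the first two derivatives of $\iota$ are bounded by $Ce^{4u}$. Also $\|\psi\circ Y_v\|_{C^2}\le Ce^{Cv}$. Hence $e^{-\sigma\tau}A_\zeta$, divided by $Ce^{Cv}(1+|\omega|)$, satisfies the hypotheses of Lemma~\ref{l.rough}. We sum that lemma over $j$, and use $\|h\|_s\le C(1+|\omega|)$. We find that $\cL_\zeta(A_\zeta h)$ is holomorphic with values in $H^s$, and
\[
\|\cL_\zeta(A_\zeta h)\|_s\le Ce^{Cv}(1+|\omega|)^2 .
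\]

By Corollary~\ref{c.LY}(2), $(1-\cL_\zeta)^{-1}$ has norm at most $4$ for $|\omega|\ge\omega_0$. By Proposition~\ref{p.unique}(2), it is holomorphic near every point $i\omega\neq0$. Near $\zeta=0$, the simple eigenvalue $1$ continues as $1-\bar\tau\zeta+O(\zeta^2)$. So there the resolvent has a simple pole, with residue $f\mapsto\bar\tau^{-1}h\int\chi f$.

Consequently there is $\sigma_2>0$, independent of $v,\vfi,\psi$, with the following properties. The function \eqref{e.Laplace}, which equals
\[
\int_D g_\zeta\cdot(1-\cL_\zeta)^{-1}\cL_\zeta(A_\zeta h)\,dy,
\]
extends meromorphically to a neighborhood of $|\re\zeta|\le\sigma_2$. Its only possible pole there is at $0$, with residue
\[
M_v=\int\vfi_v\,d\hat\mu\int\psi_v\,d\hat\mu .
\]
Away from $0$ it is bounded by $Ce^{Cv}(1+|\omega|)^2$.

Let $\Phi_v$ be the rescaling to $[0,e^{-v}]$ of a fixed smooth probability density on $[0,1]$. In the strip its Laplace transform is bounded by $Ce^{4v}(1+|\omega|)^{-4}$. We invert the Laplace transform of $\Phi_v*\cC_v^+$ and move the contour to $\re\zeta=-\sigma_2$. This gives
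\[
|\Phi_v*\cC_v^+(t)-M_v|\le Ce^{Cv-\sigma_2t}\qquad(t\ge1).
\]
We also have $|\Phi_v*\cC(t)-\cC(t)|\le Ce^{-v}$. Together with \eqref{e.mu} and \eqref{e.Cv}, this yields
\[
\Big|\cC(t)-\int\vfi\,d\mu_Y\int\psi\,d\mu_Y\Big|
\le C\big(e^{Cv-\sigma_2t}+e^{-\kappa t/4}+e^{-cv}+e^{-v}\big).
\]
Taking $v$ to be a small multiple of $t$ proves Theorem~\ref{t.B}.

\section{Dependence on the vector field}\label{s.const}

The constants were chosen in the following order. The data $\rho,\Omega,G_\pm$ determine $C_*$ and $C_0$, and then $s$, the norm $\|\cdot\|_s$ and $C_1$. The constant $C_1$ determines the truncation $k$ of Section~\ref{s.support}, and hence $C_2$. All of these precede $B_0$ and $\de$. Only afterwards do we choose $B$, $\ep$ and $\cU$. So the bound $\|h_Y\|_s\le4C_1$ and the estimate \eqref{e.tail} hold for all $Y\in\cU$. By Proposition~\ref{p.reduction}, the constants in \eqref{e.mu} are uniform on $\cU$ too.

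\begin{proof}[Proof of Corollary~\ref{c.C}]
Let $Y^n\to Y$ in $\cU$. By Proposition~\ref{p.reduction} and continuous dependence of orbits, the maps $T^{(n)}$ and the return times $\tau^{(n)}$ of $Y^n$ converge almost everywhere to $T$ and $\tau$. The densities $h_{Y^n}$ are bounded in $H^s$, hence relatively compact in $L^2$. Let $h'\in H^s$ be a limit point. Passing to the limit in
\[
\int(\psi\circ T^{(n)})\,h_{Y^n}=\int\psi\,h_{Y^n},\qquad\psi\text{ continuous},
\]
shows that $h'$ is a $T$-invariant probability density. By Proposition~\ref{p.unique}, $h'=h_Y$. So $h_{Y^n}\to h_Y$ in $L^2$.

By \eqref{e.tail} we also have $\tau^{(n)}\to\tau$ in $L^2$. Hence, for fixed $v$ and Lipschitz $F$, the integral $\int F\circ Y_v\circ\iota\,d\hat\mu$ depends continuously on $Y$. By \eqref{e.mu} it converges to $\int F\,d\mu_Y$ as $v\to\infty$, uniformly in $Y$. So $Y\mapsto\int F\,d\mu_Y$ is continuous.
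\end{proof}

\end{document}
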